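\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem*{claim1}{Claim 1}
\newtheorem*{claim2}{Claim 2}
\newtheorem*{claim3}{Claim 3}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\hull}{hull}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cantor}{2^{\omega}}
\newcommand{\btt}{\mathrm{btt}}
\newcommand{\res}{\restriction}
\renewcommand{\subset}{\subseteq}

\begin{document}

\title{A hyper-Borel-finite equivalence relation that is not hyperfinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Day and Marks showed that every hyper-Borel-finite equivalence relation has a
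highly nonuniform Borel reduction to many-one equivalence. Their hypothesis
was known to hold only for hyperfinite relations. We prove it for a free
measure preserving action of $\F_2$, answering one of their questions, and we
strengthen their conclusion so that inequivalent points receive bounded
truth-table incomparable values. The action is an inverse limit of random
finite covers, and it is hyperfinite on every null set. Hence it also gives a
Borel bounded equivalence relation that is not hyperfinite, and an immediate
successor of $E_0$ under Borel reducibility.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a weakening of hyperfiniteness that comes from the study
of Martin's conjecture. Having proved that Turing equivalence is not
hyperfinite, Slaman and Steel \cite{SS} asked whether it can at least be
exhausted by an increasing sequence of subrelations in whose classes no
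infinite sequence can be uniformly computed. Day and Marks \cite{DM} extracted
from this question a property of arbitrary countable Borel equivalence
relations, called hyper-Borel-finiteness (Definition~\ref{defn:hbf}). Their
main theorem \cite[Theorem 5.5]{DM} gives each relation with this property a
Borel reduction $f$ to many-one equivalence such that no infinite join of
distinct values of $f$ is many-one reducible to a single value. They could
verify the hypothesis only for hyperfinite relations, and they asked whether
it holds for any others \cite[Question 3.2]{DM}.

We improve their theorem in two ways (Theorem~\ref{thm:main}). The principal
improvement is to prove its hypothesis for a relation that is not hyperfinite.
We construct a free measure preserving action of $\F_2$ on Cantor space whose
orbit equivalence relation $E_*$ is hyperfinite on \emph{every} null Borel set
(Theorem~\ref{thm:null}). Such a relation is hyper-Borel-finite, so their
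theorem applies to it unconditionally, with no null set discarded. The second
improvement, a short addition to their argument, is that for every
hyper-Borel-finite relation, inequivalent points can be given values that are
incomparable under bounded truth-table reducibility.

The relation $E_*$ answers two other questions
(Corollary~\ref{cor:main}). It is Borel bounded in the sense of Boykin and
Jackson \cite{BJ}; whether such a relation can fail to be hyperfinite is
recorded as open in \cite[Section 3]{DM}. It is also an immediate successor of
$E_0$ under Borel reducibility. To our knowledge no such successor was known,
even for the measure reducibility studied by Conley and Miller \cite{CM}.

The closest earlier work on the construction is due to Greb\'ik and Lutz
\cite{GL}, which we know only from announcements. As we recall them, they show
that an isometric action with \emph{lossless expansion} is hyperfinite almost
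everywhere for every singular measure, and they suggest random actions as
candidates. The idea of using this kind of expansion is theirs. We prove that
an action with lossless expansion exists (Theorem~\ref{thm:sparse}), and we
deduce Borel hyperfiniteness on null sets, which is what hyper-Borel-finiteness
calls for.

Suppose we try to build such an action as the limit of a tower of finite
graphs, each a random cover of the last. We need every set of small density to
span barely more edges than it has vertices, with bounds independent of the
level. A set can become small abruptly, by occupying a tiny part of each fiber
at one level. A counting argument handles this. It can also become small
gradually, by being slightly biased at very many levels, and the errors in the
counting argument would then accumulate. We rule this out by running a random
walk on the set. The direction of the walk has bounded entropy, and a spectral
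gap shows that each bias reveals some information about that direction. So the
total bias over all levels is bounded.

We do not answer the question of Slaman and Steel. By \cite[Theorem 3.5]{DM}, a
positive answer is equivalent to the hypothesis holding for all countable Borel
equivalence relations. So the consequences for Turing equivalence in \cite{DM}
remain conditional.

\subsection{Preliminaries}

See \cite{K} for background on countable Borel equivalence relations. We use
that such a relation is hyperfinite if and only if it is Borel reducible to
$E_0$, that $E_0$ embeds into every nonsmooth Borel equivalence relation, and
that a free probability measure preserving action of $\F_2$ is never
hyperfinite. Logarithms are natural.

Let $\F_2=\langle a,b\rangle$, and let $W_r$ be the set of reduced words of
length $r$. We regard an $\F_2$-set $V$ as a graph by joining each $x$ to $ax$
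and $bx$. All such graphs below are simple and $4$-regular. A pair
$(x,w)\in V\times W_r$ determines a nonbacktracking walk from $x$ to $wx$.

For a finite set $A$ of vertices, $e(A)$ is the number of edges with both ends
in $A$. Say $A$ is \emph{$\epsilon$-sparse} if $e(A')\leq(1+\epsilon)|A'|$ for
all $A'\subset A$. If $A$ is not $\epsilon$-sparse, it contains a minimal set
$S$ with $e(S)>(1+\epsilon)|S|$, and by minimality
\begin{equation}\label{eq:minimal}
\text{every nonempty $B\subset S$ meets more than $(1+\epsilon)|B|$ edges of
$S$.}
\end{equation}
The preimage of an $\epsilon$-sparse set under an equivariant map of finite
$\F_2$-sets is $\epsilon$-sparse. Indeed, if a subset $A$ of the preimage has
$n_z$ points over $z$, then it has at most $\min(n_z,n_{z'})$ edges over the
edge $zz'$. So
$e(A)\leq\sum_{t\geq1}e(\{z:n_z\geq t\})\leq(1+\epsilon)|A|$.

\section{Hyper-Borel-finiteness and null sets}

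\begin{defn}[\cite{DM}, after \cite{SS}]\label{defn:hbf}
Let $E$ be a countable Borel equivalence relation on $X$, and let
$f_i\colon X\to X^\omega$ be Borel for $i\in\omega$. Then $E$ is
\emph{hyper-$(f_i)$-finite} if it is an increasing union of Borel equivalence
relations $F_n$ such that the set $\{f_i(x)(j):j\in\omega\}$ is finite whenever
it lies in $[x]_{F_n}$. It is \emph{hyper-Borel-finite} if this holds for every
such sequence $(f_i)$.
\end{defn}

Call $E$ \emph{Borel bounded} if for every Borel
$\alpha\colon X\to\omega^\omega$ there is a Borel
$\beta\colon X\to\omega^\omega$ such that $\beta(x)$ eventually dominates
$\alpha(x)$, and $\beta(x)$ and $\beta(y)$ eventually agree whenever
$x\mathrel{E}y$. Hyperfinite relations are Borel bounded \cite{BJ}.

For any $E$, any $(f_i)$ and any Borel probability measure, $E$ is
hyper-$(f_i)$-finite on some conull Borel set \cite[Theorem 3.8]{DM}. The
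difficulty is that the discarded set depends on $(f_i)$. We will therefore
control all null sets at once.

\begin{prop}\label{prop:null_suffices}
Suppose $E$ is a countable Borel equivalence relation with an invariant Borel
probability measure, and $E$ is hyperfinite on every null Borel set. Then $E$
is hyper-Borel-finite and Borel bounded.
\end{prop}
\begin{proof}
Given $(f_i)$, take a conull Borel set on which $E$ is hyper-$(f_i)$-finite.
The saturation of a null set is null, so we may shrink it to be invariant. On
its complement, use a witness to hyperfiniteness.

Given $\alpha$, the Borel--Cantelli lemma gives one element of $\omega^\omega$
that eventually dominates $\alpha(x)$ for all $x$ in an invariant conull Borel
set. Let $\beta$ take this value there. On the complement, use that hyperfinite
relations are Borel bounded.
\end{proof}

\section{Random lifts}

Let $V$ be a finite $\F_2$-set. An \emph{$N$-lift} of $V$ is the set
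$V\times\{1,\dots,N\}$ with an action $s(u,i)=(su,\pi_{s,u}(i))$ for
$s\in\{a,b\}$, where the $\pi_{s,u}$ are permutations. The \emph{fiber} over
$u$ is $\{u\}\times\{1,\dots,N\}$. In a \emph{random} $N$-lift the $\pi_{s,u}$
are independent and uniform.

Our first lemma is a first moment computation of a standard kind. The point is
that its density threshold does not depend on $V$.

\begin{lemma}\label{lem:count}
Fix $V$ and $\epsilon>0$. With probability tending to $1$ as $N\to\infty$,
every subset of a random $N$-lift of $V$ with at most $\exp(-6/\epsilon)N$
points in each fiber is $\epsilon$-sparse.
\end{lemma}
\begin{proof}
Otherwise some nonempty set $S$ obeying the same bound satisfies
\eqref{eq:minimal}. Let $n=|S|$, and let $n_u$ be the number of its points over
$u$. For an edge $\xi=uv$ of $V$, let $q_\xi$ be the number of edges of $S$
over $\xi$, and put $m_\xi=\min(n_u,n_v)$ and $M_\xi=\max(n_u,n_v)$. Then
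$q_\xi\leq m_\xi$ and $\sum_\xi(m_\xi+M_\xi)=4n$. Put $t_u=\log(N/n_u)$. Terms
with $n_u=0$ or $q_\xi=0$ are omitted below.

Apply \eqref{eq:minimal} to the points of $S$ in fibers with $t_u>t$, and
integrate over $t\geq0$. This gives
\begin{equation}\label{eq:weighted}
\sum_\xi q_\xi\log(N/m_\xi)\geq(1+\epsilon)\sum_u n_ut_u.
\end{equation}

Now fix numbers $(n_u)$ and $(q_\xi)$ satisfying \eqref{eq:weighted}. There are
at most $\exp(n+\sum_u n_ut_u)$ sets with these fiber sizes. For each of them,
the probability of having $q_\xi$ edges over $\xi$ is at most
\[
\binom{m_\xi}{q_\xi}\Big(\frac{M_\xi}{N}\Big)^{q_\xi}
\leq\exp(m_\xi+M_\xi)\Big(\frac{m_\xi}{N}\Big)^{q_\xi},
\]
because $q_\xi\log(M_\xi/m_\xi)\leq m_\xi\log(M_\xi/m_\xi)\leq M_\xi$. These
events are independent for different $\xi$. So the probability that some set
realizes these numbers is at most $\exp(5n-\epsilon\sum_u n_ut_u)$.

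We have $\epsilon t_u\geq\max(6,\epsilon\log(N/n))$, and for each $n$ there are
at most $(n+1)^{3|V|}$ choices of the numbers. Hence the probability of failure
is at most
\[
\sum_{n\geq1}(n+1)^{3|V|}\exp\big(5n-n\max(6,\epsilon\log(N/n))\big),
\]
which tends to $0$ by dominated convergence.
\end{proof}

Next we need a spectral gap for every random walk that branches regularly,
however unevenly it is distributed on $V$. For each integer $\ell\geq1$, fix
$r=r(\ell)$ with $(r+1)2^{1-r/(2\ell)}\leq1/4$.

\begin{defn}
Let $\lambda$ be a probability measure on $V\times W_r$, with marginal $\nu$ on
$V$. We call $\lambda$ an \emph{$\ell$-diffuse walk} if
\begin{enumerate}
\item $\lambda(u,w)=\lambda(wu,w^{-1})$ for all $u$ and $w$, and
\item $\lambda(\{u\}\times W)\leq2^{1-j/\ell}\nu(u)$ whenever $0\leq j\leq r$
and the words in $W\subset W_r$ all have the same first $j$ steps.
\end{enumerate}
\end{defn}

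The image of an $\ell$-diffuse walk under an equivariant map is
$\ell$-diffuse. We write $\avg_u$ for the uniform average over the fiber of
$u$.

We use the strong convergence theorem of Bordenave and Collins \cite{BC} in the
following form. Let $P$ be a noncommutative polynomial in finitely many
variables and their inverses, with coefficients in $M_m(\mathbb{C})$. Evaluate
$P$ at independent uniform $N\times N$ permutation matrices, and restrict it to
$\mathbb{C}^m\otimes\mathbf{1}^\perp$. As $N\to\infty$, its operator norm
converges in probability to the norm of $P$ in the regular representation of
the free group on the variables.

\begin{lemma}\label{lem:gap}
Fix $V$ and $\ell$. With probability tending to $1$ as $N\to\infty$, a random
$N$-lift of $V$ has the following property. For every $\ell$-diffuse walk
$\lambda$ on $V$, and every real function $\psi$ on the lift with average $0$
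on each fiber,
\begin{equation}\label{eq:gap}
\sum_{u,w}\lambda(u,w)\avg_u\big(\psi(z)\psi(wz)\big)
\leq\frac12\sum_u\nu(u)\avg_u\big(\psi(z)^2\big).
\end{equation}
\end{lemma}
\begin{proof}
Put $c(u,w)=\lambda(u,w)/\sqrt{\nu(u)\nu(wu)}\in[0,1]$, with $c(u,w)=0$ if
$\lambda(u,w)=0$. Define $(T_c\Psi)(z)=\sum_wc(u,w)\Psi(wz)$ for $z$ over $u$.
Taking $\Psi(z)=\sqrt{\nu(u)}\psi(z)$, we see that it suffices to show
$\|T_c\|\leq1/2$ on the functions with average $0$ on each fiber.

The operator $T_c$ is a polynomial in the $\pi_{s,u}^{\pm1}$ with matrix
coefficients. Let $\Lambda$ be the free group on generators $\tau_{s,u}$. In
the regular representation, $T_c$ becomes the operator given by the same
formula on $\ell^2(V\times\Lambda)$, where $s(u,\gamma)=(su,\tau_{s,u}\gamma)$.
The graph on $V\times\Lambda$ is a forest. We bound the norm there as in the
proof of Haagerup's inequality.

Fix an end in each tree. A nonbacktracking walk of length $r$ takes $j$ steps
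toward the end and then $r-j$ steps away from it, for some $0\leq j\leq r$.
Split $T_c=\sum_jT_j$ accordingly. The walks of type $j$ from a given point
share their first $j$ steps. The reversals of the walks of type $j$ into a
given point share their first $r-j$ steps. Write
\[
c(u,w)=\Big(\frac{\lambda(u,w)}{\nu(u)}\Big)^{1/2}
\Big(\frac{\lambda(wu,w^{-1})}{\nu(wu)}\Big)^{1/2}.
\]
The Cauchy--Schwarz inequality and diffuseness now give
\[
\|T_j\|\leq\big(2^{1-j/\ell}\,2^{1-(r-j)/\ell}\big)^{1/2}=2^{1-r/(2\ell)}.
\]
So the limiting norm of $T_c$ is at most $1/4$.

Finally, $\|T_c-T_{c'}\|\leq\sum_{u,w}|c(u,w)-c'(u,w)|$ for every $N$. The
functions $c$ arising from $\ell$-diffuse walks have a finite $1/8$-net in this
metric. Apply strong convergence, with error $1/8$, to each member of the net.
\end{proof}

We now build the tower. Let $V_0=\mathbb{Z}/5\mathbb{Z}$, where $a$ adds $1$
and $b$ adds $2$. For $k\geq1$, choose an $N_k$-lift $V_k$ of $V_{k-1}$, with
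$N_k\geq2$, so that:
\begin{enumerate}
\item[(T1)] For $1\leq\ell\leq k$, every subset of $V_k$ with at most
$\exp(-6\ell)N_k$ points in each fiber is $1/\ell$-sparse.
\item[(T2)] For $1\leq\ell\leq k$, the conclusion of Lemma~\ref{lem:gap} holds.
\item[(T3)] $V_k$ is connected and has girth greater than $k$.
\end{enumerate}
This is possible. In a random $N$-lift of a fixed connected graph, the numbers
of cycles of lengths up to $k$ converge jointly to independent Poisson
variables \cite{GJR}. So the girth exceeds $k$ with probability bounded away
from $0$, while (T1) and (T2) hold with probability tending to $1$.
Connectedness follows from (T2). A nontrivial invariant subset of $V_k$ would
occupy the same proportion of each fiber. Its indicator function minus this
proportion would violate \eqref{eq:gap} for the uniform measure on
$V_{k-1}\times W_{r(1)}$, which is $1$-diffuse.

Let $X$ be the inverse limit of the $V_k$, which is a Cantor space, and let
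$\mu$ be the limit of the uniform measures. The action of $\F_2$ on $X$
preserves $\mu$, and by (T3) it is free and ergodic. Let $E_*$ be its orbit
equivalence relation. Then $E_*$ is not hyperfinite on any invariant Borel set
of positive measure.

\section{Small sets in the tower}

We show that the tower has lossless expansion, uniformly in the level. As in
Kakutani's theorem on product measures, we quantify the bias at each level by a
Hellinger distance.

\begin{thm}\label{thm:sparse}
For every $\epsilon>0$ there is $\delta>0$ such that for all $K$, every subset
of $V_K$ of size at most $\delta|V_K|$ is $\epsilon$-sparse.
\end{thm}
\begin{proof}
We may assume $\epsilon=1/\ell$. Let $r=r(\ell)$, and put
\[
C=12r+2\ell,\qquad \eta=\epsilon/12,\qquad B=8/\eta,\qquad
J=\lceil4C/\eta\rceil,\qquad M=2C/\eta.
\]
Let $L_0=\max(\exp(12\ell),N_1,\dots,N_{2\ell})$ and $L_j=L_0B^{5j}$. Choose
$\delta$ so that $10\delta\exp(4L_JM)\leq\eta/2$. None of these numbers depends
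on $K$. Suppose for a contradiction that $S\subset V_K$ is minimal with
$e(S)>(1+\epsilon)|S|$, and that $|S|\leq\delta|V_K|$.

Degrees will be computed in $S$. By \eqref{eq:minimal}, every degree is at
least $2$. Moreover, no nonbacktracking walk in $S$ visits $\ell$ consecutive
vertices of degree $2$. If they were distinct, they would meet at most
$\ell+1=(1+\epsilon)\ell$ edges. If not, they would include a cycle meeting
only as many edges as it has vertices.

Choose a directed edge of $S$ uniformly at random, and extend it to a
nonbacktracking walk of length $r$ in $S$, choosing each further step
uniformly. Let $x$ be the initial point and $w$ the word of the walk, and let
$\lambda$ be the law of $(x,w)$. A walk $x_0,\dots,x_r$ has probability
\[
\frac1{2e(S)}\prod_{i=1}^{r-1}\frac1{\deg(x_i)-1},
\]
which is invariant under reversal. Given $x$, any specified first $j\geq1$
steps have probability at most
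$2^{-\lfloor(j-1)/\ell\rfloor}\leq2^{1-j/\ell}$. So $\lambda$ is
$\ell$-diffuse.

Write $x^k$ for the image of $x$ in $V_k$, and let $\lambda_k$ and $\nu_k$ be
the laws of $(x^k,w)$ and $x^k$. For $z\in V_k$ over $u\in V_{k-1}$, define
\[
\varphi_k(z)=N_k\frac{\nu_k(z)}{\nu_{k-1}(u)},\qquad
H_k(u)=\avg_u\big((\sqrt{\varphi_k}-1)^2\big),
\]
with $\varphi_k=1$ on fibers of measure $0$. Thus $\avg_u\varphi_k=1$. We
abbreviate $\varphi_k(x^k)$ to $\varphi_k(x)$, and regard $H_k=H_k(x^{k-1})$ as
a random variable. Sums and products over $k$ run from $1$ to $K$. Every point
of $S$ has $\nu_K$-measure at least $1/(2|S|)$, so
\begin{equation}\label{eq:large}
\prod_k\varphi_k(x)=\frac{|V_K|\,\nu_K(x)}{5\,\nu_0(x^0)}\geq\frac1{10\delta}.
\end{equation}

First we bound the total bias.

\begin{claim1}
$\Ex\sum_kH_k\leq C$.
\end{claim1}
\begin{proof}\renewcommand{\qedsymbol}{$\square$ Claim 1.}
Put
\[
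D_k=\sum_{u,w}\lambda_{k-1}(u,w)
\avg_u\Big(\big(\sqrt{\varphi_k(z)}-\sqrt{\varphi_k(wz)}\big)^2\Big).
\]
Let $p_u$ be the law of $x^k$ given $x^{k-1}=u$, so $p_u=\varphi_k/N_k$ on the
fiber of $u$. Let $p_{u,w}$ be the law of $x^k$ given both $x^{k-1}=u$ and the
word $w$. Invariance under reversal gives $p_{u,w}(z)=p_{wu,w^{-1}}(wz)$. So
the average appearing in $D_k$ is at most
\[
2\big\|\sqrt{p_u}-\sqrt{p_{u,w}}\big\|_2^2
+2\big\|\sqrt{p_{wu}}-\sqrt{p_{wu,w^{-1}}}\big\|_2^2,
\]
and these two terms have the same $\lambda_{k-1}$-mean. Now
$\|\sqrt p-\sqrt q\|_2^2$ is at most the relative entropy of $p$ with respect
to $q$. Therefore $D_k\leq4I(w;x^k\mid x^{k-1})$, where $I$ is conditional
mutual information. By the chain rule,
\[
\sum_kD_k\leq4\log|W_r|\leq6r.
\]

For the lower bound, suppose $k\geq\ell$. Let $m(u)=\avg_u\sqrt{\varphi_k}$,
and let $\psi=\sqrt{\varphi_k}-m(u)$ on the fiber of $u$. Replacing
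$\sqrt{\varphi_k}$ by $\psi$ can only decrease $D_k$, since constants are
orthogonal to functions of average $0$. Expanding the square and applying (T2)
to $\lambda_{k-1}$ gives
\[
D_k\geq\sum_u\nu_{k-1}(u)\avg_u(\psi^2).
\]
Also $\avg_u(\psi^2)=1-m(u)^2\geq1-m(u)=H_k(u)/2$. So $\Ex H_k\leq2D_k$. For
$k<\ell$ we use $H_k\leq2$.
\end{proof}

Since the total bias is bounded, the product \eqref{eq:large} is usually large
because of a single large factor.

\begin{claim2}
With probability at least $1-\eta$, there is $k$ with $\varphi_k(x)>L_J$.
\end{claim2}
\begin{proof}\renewcommand{\qedsymbol}{$\square$ Claim 2.}
Write $L=L_J$ and $\varphi=\varphi_k$. We have
$\varphi^2=(\varphi-1)^2+(2\varphi-1)$. Where $\varphi\leq L$, the first term
is at most $4L(\sqrt\varphi-1)^2$. The second term has average $1$ on each
fiber and is positive where $\varphi>L$. Hence
\[
\Ex\big(\varphi(x)1_{\varphi(x)\leq L}\mid x^{k-1}=u\big)
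=\avg_u(\varphi^21_{\varphi\leq L})\leq1+4LH_k(u).
\]
It follows that $\prod_k\varphi_k(x)1_{\varphi_k(x)\leq L}\exp(-4LH_k)$ has
expectation at most $1$. By \eqref{eq:large}, the probability that all
$\varphi_k(x)\leq L$ and $\sum_kH_k\leq M$ is at most
$10\delta\exp(4LM)\leq\eta/2$. By Claim 1,
$\Prob(\sum_kH_k>M)\leq\eta/2$.
\end{proof}

Next we compare adjacent points. Let $y=sx$ be the second point of the walk, so
that $(x,y)$ is a uniformly random directed edge of $S$.

\begin{claim3}
With probability at least $1-\eta$, we have
$B^{-2}\leq\varphi_k(x)/\varphi_k(y)\leq B^2$ for all $k$.
\end{claim3}
\begin{proof}\renewcommand{\qedsymbol}{$\square$ Claim 3.}
Fix one of the four letters $s_0$. Stopping at the first $k\geq0$ for which
$\Prob(s=s_0\mid x^k)<1/B$, we see that the probability that there is such a
$k$ and $s=s_0$ is at most $1/B$. Outside these four events,
$\nu_k(y^k)\geq\nu_k(x^k)/B$ for all $k$. This is because $y^k$ has law
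$\nu_k$, and $x^k=u$ and $s=s_0$ together imply $y^k=s_0u$. The same holds with
$x$ and $y$ exchanged. So with probability at least $1-8/B=1-\eta$, all the
ratios $\nu_k(x^k)/\nu_k(y^k)$ lie in $[1/B,B]$.
\end{proof}

We now choose a threshold that rarely separates adjacent points. If
$\varphi\geq4$ then $\varphi\leq4(\sqrt\varphi-1)^2$. So
$\Prob(\varphi_k(x)\geq4)\leq4\Ex H_k$, and by Claim 1 the expected number of
$k$ with $\varphi_k(x)\geq4$ is at most $4C$. The intervals
$[B^{-2}L_j,B^2L_j]$ for $1\leq j\leq J$ are disjoint subsets of $[4,\infty)$.
So we can fix $j$ such that, with probability at least $1-4C/J\geq1-\eta$, no
$\varphi_k(x)$ lies in the $j$th interval.

Let $S_k$ be the set of points of $S$ for which $k$ is least with
$\varphi_k>L_j$. By the choice of $j$ and Claims 2 and 3, with probability at
least $1-3\eta$ the points $x$ and $y$ lie in the same $S_k$. That is,
\[
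\sum_ke(S_k)\geq(1-\epsilon/4)e(S).
\]
If $k\leq2\ell$, then $S_k$ is empty, since $\varphi_k\leq N_k\leq L_0$. If
$k>2\ell$, then $\{z\in V_k:\varphi_k(z)>L_j\}$ has at most $N_k/L_0$ points in
each fiber, so it is $\epsilon/2$-sparse by (T1). Its preimage in $V_K$ is
therefore $\epsilon/2$-sparse, and contains $S_k$. Thus
\[
(1+\epsilon/2)|S|\geq(1-\epsilon/4)e(S)>(1-\epsilon/4)(1+\epsilon)|S|
\geq(1+\epsilon/2)|S|,
\]
a contradiction.
\end{proof}

\section{Null sets are hyperfinite}

A null set is covered by a small open set, which is an increasing union of
small clopen sets. Each of these is nearly a forest. We will break the
remaining cycles at widely separated edges, without ever revising an earlier
choice. To allow this, we first close the clopen sets under short paths, much
as one takes closures in a Hrushovski construction. We then use the familiar
fact that sparse graphs can be dismantled by deleting leaves and long paths.

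Fix an even number $R\geq2$, put $L=12R$, and take $\delta$ from
Theorem~\ref{thm:sparse} for $\epsilon=1/(2L)$. We consider only levels $j$ so
large that $V_j$ has girth greater than $L$ and $L\leq\delta|V_j|/2$. Call a
subset of $V_j$ \emph{convex} if it contains every path of length at most $L$
whose endpoints it contains. Let $\hull(C)$ be the least convex set containing
$C$.

\begin{lemma}\label{lem:hull}
If $C\subset V_j$ and $|C|\leq\delta|V_j|/(4L+4)$, then
$|\hull(C)|\leq\delta|V_j|/2$. The preimage of $\hull(C)$ in $V_{j+1}$ is the
hull of the preimage of $C$.
\end{lemma}
\begin{proof}
We obtain the hull by repeatedly adding the interior of a path of length at
most $L$ whose endpoints are in the current set and whose interior is outside
it. Each step adds $t$ vertices, where $1\leq t<L$, and at least $t+1$ edges.
So each set $A$ along the way satisfies $e(A)\geq(1+1/L)(|A|-|C|)$. If
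$|A|\leq\delta|V_j|$, then also $e(A)\leq(1+1/(2L))|A|$, and hence
$|A|\leq(2L+2)|C|\leq\delta|V_j|/2$. As each step adds fewer than
$\delta|V_j|/2$ vertices, the bound follows by induction.

Each added path lifts to a path through any given point over it, so the
preimage of the hull lies in the hull of the preimage. The preimage of a convex
set is convex, since paths of length at most $L$ project to paths.
\end{proof}

\begin{lemma}\label{lem:peel}
Suppose $A\subsetneq B\subset V_j$, where $A$ is convex and
$|B|\leq\delta|V_j|$. Then $B\setminus A$ contains either a vertex with at most
one neighbor in $B$, or a path of $R$ vertices each having exactly two
neighbors in $B$.
\end{lemma}
\begin{proof}
Suppose not, and put $D=B\setminus A$. Let $t$ be the number of vertices of $D$
with at least three neighbors in $B$, and let $p$ be the number of edges
between $D$ and $A$. The remaining vertices of $D$ have two neighbors in $B$,
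and they form paths with fewer than $R$ vertices each. Exactly two edges of $B$
leave each of these paths, so there are at most $(4t+p)/2$ paths. Hence
\[
|D|\leq2R(t+p).
\]
Summing degrees gives $2e(D)+p\geq2|D|+t$. Since $D$ is $1/(2L)$-sparse,
$t\leq|D|/L+p$.

Extend each edge from $A$ into $D$ to a nonbacktracking walk of $L/2$ steps in
$B$. By convexity and girth, it visits $L/2$ distinct vertices of $D$. Two of
these walks cannot meet in $D$, since they would then yield a path of length at
most $L$ from $A$ to $A$ through $D$. So $p\leq2|D|/L$. Altogether,
$|D|\leq10R|D|/L<|D|$, a contradiction.
\end{proof}

A locally finite Borel graph has \emph{Borel asymptotic dimension at most $d$}
if for every $r$ its vertices can be partitioned into $d+1$ Borel sets whose
$r$-components have uniformly bounded diameter. Here the $r$-components of a
set are obtained by joining its points at distance at most $r$. A locally
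finite Borel graph of finite Borel asymptotic dimension generates a hyperfinite
equivalence relation \cite[Theorem 7.1]{CJMST}.

\begin{thm}\label{thm:null}
If $Y\subset X$ is a $\mu$-null Borel set, then $E_*\res Y$ is hyperfinite.
\end{thm}
\begin{proof}
We may assume $Y$ is invariant. We show that the graph on $Y$ has Borel
asymptotic dimension at most $2$. Fix $r\geq1$, let $R=8r$, and take $L$ and
$\delta$ as above.

Choose an open set $U\supseteq Y$ with $\mu(U)\leq\delta/(4L+4)$. For large
$j$, let $C_j$ be the set of points of $V_j$ whose preimage in $X$ lies in $U$.
By Lemma~\ref{lem:hull}, the sets $\hull(C_j)$ have density at most $\delta$,
and their preimages in $X$ increase and cover $U$. By repeated use of
Lemma~\ref{lem:peel}, we can dismantle $\hull(C_j)$ down to the preimage of
$\hull(C_{j-1})$, or down to the empty set for the first $j$.

Reverse these finite sequences of deletions, concatenate them, and lift to $X$.
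We obtain clopen sets $\emptyset=A_0\subset A_1\subset\cdots$ covering $Y$ such
that each component of $A_{n+1}\setminus A_n$ is one of the following:
\begin{enumerate}
\item a single vertex with at most one neighbor in $A_n$;
\item an \emph{ear}, meaning a path of $R$ vertices whose two ends each have
one neighbor in $A_n$ and whose other vertices have none.
\end{enumerate}

From now on we work in $Y$. Call the middle edge of each ear a \emph{cut edge}.
A vertex of type (1) has its neighbor in $A_n$ as its \emph{parent}, and is a
\emph{root} if there is no such neighbor. The parent of a vertex in an ear is
the next vertex on the way to $A_n$, moving away from the cut edge. Every edge
is either a cut edge or joins a vertex to its parent. Following parents from
any $x$, we reach a root after some finite number $d(x)$ of steps. All of this
is Borel.

We claim that distinct cut edges are at distance at least $R/2=4r$. Consider a
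path between two of them, and let $n$ be least such that $A_{n+1}$ contains
both. One of the two is in an ear of $A_{n+1}\setminus A_n$. If the path stays
in $A_{n+1}$, it must run from the middle of this ear out through one end,
which takes $R/2$ steps. Otherwise, let $m>n$ be least such that $A_{m+1}$
contains the path. The path has an interior vertex in $A_{m+1}\setminus A_m$.
That vertex has two neighbors in $A_{m+1}$, so it lies in an ear, and the path
traverses that entire ear. This proves the claim.

Let $Z$ be the set of points within distance $r$ of a cut edge. By the claim,
the $r$-components of $Z$ have diameter at most $2r+1$. Partition
$Y\setminus Z$ into two sets according to the parity of
$\lfloor d(x)/r\rfloor$. Suppose $x$ and $y$ lie in the same one of these sets
and are at distance at most $r$. The path between them contains no cut edge, so
$|d(x)-d(y)|\leq r$. Hence $\lfloor d(x)/r\rfloor=\lfloor d(y)/r\rfloor=m$ for
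some $m$, and $x$ and $y$ have the same ancestor at depth $\max(0,(m-1)r)$. So
all points in an $r$-component of this set share that ancestor, and the
component has diameter at most $4r$.
\end{proof}

\section{Nonuniform reductions}

Recall that $x\leq_{\btt}y$ if there are $k$ and computable functions
$\rho_1,\dots,\rho_k$ such that $x(n)$ is a total computable function of $n$
and the bits $y(\rho_1(n)),\dots,y(\rho_k(n))$. We need the following form of
the theorem of Day and Marks. Its last two clauses are established in the
course of their proof, the last one being their Claim 2.

\begin{thm}[{\cite[Theorem 5.5]{DM}}]\label{thm:DM}
Let $E$ be a hyper-Borel-finite equivalence relation on $\cantor$, and let
$h_i\colon\cantor\to\cantor$, for $i\in\omega$, be Borel functions with
incomputable values. There are Borel functions $f,g\colon\cantor\to\cantor$,
with $f$ injective, and an infinite computable set $D$ such that:
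\begin{enumerate}
\item[(a)] $x\mathrel{E}y$ implies $f(x)\equiv_1f(y)$, and $f(x)\equiv_mf(y)$
implies $x\mathrel{E}y$.
\item[(b)] $f(x)$ and $h_i(x)$ are $\leq_m$-incomparable for all $x$ and $i$.
\item[(c)] $\bigoplus_if(x_i)\nleq_mf(x)$ for all $x$ and all infinite
sequences $(x_i)$ of distinct reals.
\item[(d)] $f(x)\res D=g(x)\res D$, and the values of $g$ at finitely many
distinct points are mutually $1$-generic.
\item[(e)] If $z\leq_mf(x)$ is incomputable, then $z\res A\leq_mg(y)$ for some
infinite computable $A$ and some $y\mathrel{E}x$.
\end{enumerate}
\end{thm}

We can now prove the main theorem. We identify $X$ with $\cantor$.

\begin{thm}\label{thm:main}
The relation $E_*$ is hyper-Borel-finite and not hyperfinite. Let $E$ be $E_*$,
or any other hyper-Borel-finite equivalence relation on $\cantor$, and let
$f_i\colon\cantor\to\cantor$, for $i\in\omega$, be Borel. Then there is an
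injective Borel $f\colon\cantor\to\cantor$ such that for all $x$ and $y$:
\begin{enumerate}
\item If $x\mathrel{E}y$, then $f(x)\equiv_1f(y)$.
\item If $f(y)\leq_{\btt}f(x)$, then $x\mathrel{E}y$.
\item $f(x)$ is incomputable, and no incomputable $z\leq_mf(x)$ is computable
from any $f_i(x)$.
\item $\bigoplus_if(x_i)\nleq_mf(x)$ for every infinite sequence $(x_i)$ of
distinct reals.
\end{enumerate}
\end{thm}
\begin{proof}
We have seen that $E_*$ is not hyperfinite. It is hyper-Borel-finite by
Theorem~\ref{thm:null} and Proposition~\ref{prop:null_suffices}.

Let $h_{i,e}(x)$ be the output of the $e$th Turing functional on $f_i(x)$ if
this is an incomputable element of $\cantor$, and $0'$ otherwise. Apply
Theorem~\ref{thm:DM} to these functions. Then (1) and (4) are immediate, and
(3) follows from (b) and (d).

For (2), suppose $f(y)\leq_{\btt}f(x)$ using queries $\rho_1,\dots,\rho_k$. We
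choose infinite computable sets $D=A_0\supseteq\dots\supseteq A_k$ and points
$y_j\mathrel{E}x$ so that $g(y_j)$ computes the function
$n\mapsto f(x)(\rho_j(n))$ on $A_j$. Given $A_{j-1}$ with increasing
enumeration $(n_t)$, let $z(t)=f(x)(\rho_j(n_t))$, so $z\leq_mf(x)$. If $z$ is
computable, put $A_j=A_{j-1}$ and $y_j=x$. Otherwise take $A$ and $y_j$ from
(e), and put $A_j=\{n_t:t\in A\}$.

Now $g(y)\res A_k=f(y)\res A_k$ is computable from
$g(y_1)\oplus\dots\oplus g(y_k)$. But if $G\oplus H$ is $1$-generic and $A$ is
infinite and computable, then $H$ does not compute $G\res A$. Indeed, any
initial segment of $G\oplus H$ could be extended to make the computation
converge and be wrong at some $n\in A$. So by (d), $y$ is one of the $y_j$, and
$x\mathrel{E}y$.
\end{proof}

\begin{cor}\label{cor:main}
\leavevmode
\begin{enumerate}
\item There is a Borel bounded countable Borel equivalence relation that is not
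hyperfinite.
\item $E_0<_BE_*$, and every Borel equivalence relation $F\leq_BE_*$ satisfies
either $F\leq_BE_0$ or $E_*\leq_BF$.
\item If the question of Slaman and Steel has a positive answer, then every
Borel equivalence relation between $\equiv_1$ and $\equiv_{\btt}$ on $\cantor$
is a universal countable Borel equivalence relation.
\end{enumerate}
\end{cor}
\begin{proof}
Part (1) holds for $E_*$ by Theorem~\ref{thm:null} and
Proposition~\ref{prop:null_suffices}. Part (3) follows from
Theorem~\ref{thm:main}, since a positive answer makes every countable Borel
equivalence relation hyper-Borel-finite \cite[Theorem 3.5]{DM}.

For (2), we have $E_0<_BE_*$ because $E_*$ is not hyperfinite. We first show
that $E_*\leq_BE_*\res B$ for every invariant conull Borel set $B$. Embed $E_0$
into $E_*\res B$, and let $Y\subset B$ be the saturation of the range. Then
$E_*\res Y$ is hyperfinite, so $Y$ is null. By Theorem~\ref{thm:null}, the
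restriction of $E_*$ to $Y\cup(X\setminus B)$ reduces to $E_0$, and hence to
$E_*\res Y$. Combine this reduction with the identity on $B\setminus Y$.

Now let $\theta$ be a Borel reduction of $F$ to $E_*$. The saturation of its
range is analytic, so by ergodicity it is null or conull. If it is null, then
$F\leq_BE_0$ by Theorem~\ref{thm:null}. If it is conull, Jankov--von Neumann
uniformization gives a measurable $\sigma$ with
$\theta(\sigma(x))\mathrel{E_*}x$ almost everywhere. On some invariant conull
Borel set $B$, the map $\sigma$ is a Borel reduction of $E_*\res B$ to $F$.
Hence $E_*\leq_BF$.
\end{proof}

\section{Open questions}

Theorem~\ref{thm:main} shows that the question of Slaman and Steel cannot be
settled by proving that hyper-Borel-finite relations are hyperfinite, or even
hyperfinite almost everywhere. On the other hand,
Proposition~\ref{prop:null_suffices} has no analogue that applies to Turing
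equivalence. That relation is not hyperfinite on any of the disjoint sets
$\{c\oplus y:y\in\cantor\}$, and for any probability measure all but countably
many of them are null. The following is a natural next case.

\begin{question}
Is the free part of the shift action of $\F_2$ on $2^{\F_2}$
hyper-Borel-finite? Is there a hyper-Borel-finite equivalence relation that is
not treeable?
\end{question}

Steifer \cite{St} has recently shown that Turing equivalence is not a universal
countable Borel equivalence relation. So a positive answer to our last question
would give a negative answer to the question of Slaman and Steel.

\begin{question}
Can $\leq_{\btt}$ be replaced by $\leq_T$ in Theorem~\ref{thm:main}.(2)?
\end{question}

\end{document}
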